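\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\begin{document}

\title{Effective Ridout type bounds for values of $G$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F\notin\Q(z)$ be a $G$-function with rational Taylor coefficients. We prove an effective lower bound for the non-zero differences $|F(a/b)-n/(B\,b^m)|$, valid for all $B\ge1$ and $m\ge0$ as soon as $b>(c|a|)^{1+\eps}$, where $c=c(F,\eps)$. The bound is essentially $(B^2b^m)^{-\kappa}$ with $\kappa=\log b/\log|b/a|$.

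A theorem of Fischler and Rivoal requires $b>(c|a|)^{3(N+2)}$, where $N$ is the order of a differential equation of $F$. Our result replaces $3(N+2)$ with $1+\eps$ if $F$ is transcendental, and with $k/(k-1)+\eps$ if $F$ is algebraic of degree $k$. In general the numbers $1$ and $k/(k-1)$ cannot be lowered. The result also makes Zudilin's irrationality exponent $2+\eps$ effective and frees it from all independence assumptions. A companion bound for linear forms controls all repetitions of blocks in the $b$-ary expansion of $F(a/b)$. The proofs use non-diagonal graded Pad\'e approximants, with an elementary substitute for the zero estimate.
\end{abstract}

\section{Introduction}

We study how well the value of a $G$-function at a rational point $a/b$ can be approximated by fractions whose denominator is divisible by a given power of $b$. We look for a lower bound which is effective, which applies to every $G$-function with rational coefficients, and which asks as little as possible of $a/b$. We begin with the known results.

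\begin{defi}
A series $F(z)=\sum_{n\ge0}a_nz^n\in\Q[[z]]$ is a $G$-function if it is annihilated by a non-zero operator in $\Q(z)[d/dz]$, and if both $|a_n|$ and the least common denominator of $a_0,\dots,a_n$ grow at most exponentially with $n$.
\end{defi}

Siegel allowed algebraic coefficients; here they are always rational. For an irrational real number $\alpha$, we write $\mu(\alpha)$ for its irrationality exponent. As in \cite{AmB}, $v_b(\alpha)$ is the infimum of the $v$ such that $|\alpha-n/b^m|\ge b^{-m(1+v)}$ for all $n\in\Z$ and all large $m$. Irrational values of $G$-functions are expected to satisfy $\mu=2$ and $v_b=0$.

\medskip

By the work of Galochkin \cite{Gal}, Bombieri \cite{Bom} and the Chudnovskys \cite{CC85} (see also \cite{And}), $F(a/b)$ is irrational if $F\notin\Q(z)$ and $b$ is large in terms of $a$ and $F$. Zudilin \cite{Zud} showed that $b>C(\eps)|a|^{2+\eps}$ is enough for this, and that $\mu(F(a/b))\le2+\eps$ when $b$ is large in terms of $F$, $a$ and $\eps$. His measure is not effective. He also assumes that the functions in a differential system containing $F$ are independent, and algebraically so if there are at least three of them. For restricted denominators, the following is known.

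\begin{theo}[Fischler--Rivoal \cite{FR}]\label{thFR}
Let $F\notin\Q(z)$ be a $G$-function and $t\ge0$. There are effective constants $c_1,c_2,c_4>0$ depending on $F$, and $c_3>0$ depending on $F$ and $t$, with the following property. If $a\ne0$, $b>(c_1|a|)^{c_2}$, $1\le B\le b^t$ and $m\ge c_3\log b/\log(|a|+1)$, then $F(a/b)\notin\Q$ and
$$
\Big|F\Big(\frac ab\Big)-\frac n{B\,b^m}\Big|\ge\frac1{B\,b^m\,(|a|+1)^{c_4m}}\qquad(n\in\Z).
$$
\end{theo}

Their proof gives $c_2=3(N+2)$, where $N$ is the least order of an inhomogeneous differential equation of $F$. For the dilogarithm they find $c_2=12$ and $c_4=10^6$.

More is known for particular functions. Bombieri and Mueller \cite{BM} obtained for $(1-a/b)^{1/k}$ an effective irrationality exponent close to $2\log b/\log|b/a|$. V\"a\"an\"anen \cite{Vaa} treated restricted denominators for a class of functions with explicit Pad\'e approximants. Recently, OpenAI \cite{OAI} proved that $\mu(\pi)=2$. The method was extended to logarithms of rational numbers in \cite{LJZ} and to Ridout's theorem for $\pi$ in \cite{Yu}; it is ineffective and it relies on the exponential function. For powers of logarithms, Chudnovsky \cite{Chu26} proves $\mu(\log^j(1+1/b))\le2+\eps$ for $b\ge b_0(j,\eps)$. As far as we know, Theorem~\ref{thFR} is still the best effective statement of its kind that covers all $G$-functions.

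\medskip

Here is our main result. The degree of $F$ means its degree over $\Q(z)$, which is $\infty$ if $F$ is transcendental.

\begin{theo}\label{thmain}
Let $F$ be a $G$-function of degree $k\in\{2,3,\dots,\infty\}$. There is an effective constant $c_0>0$, depending only on $F$, with the following property. Let $0<\eps\le\frac12$, let $a\ne0$ and $b$ be integers, and put
$$
C=\eps^{-c_0},\qquad A=(e^C|a|)^{1+\eps}.
$$
Assume that $b>A$, and let $\kappa=\log b/\log(b/A)$.

$(i)$ For all integers $n$, $B\ge1$ and $m\ge0$ such that $n/(B\,b^m)\ne F(a/b)$, we have
\begin{equation}\label{eqmain}
\Big|F\Big(\frac ab\Big)-\frac n{B\,b^m}\Big|\ge\frac1{b^C\,(B^{2+\eps}\,b^m)^\kappa}.
\end{equation}

$(ii)$ If $\kappa<k$, in particular if $F$ is transcendental, then $F(a/b)\notin\Q$.
\end{theo}

The new statement is $(i)$. Part $(ii)$ is a variant of the classical results quoted above; we prove it because we need it in this uniform shape.

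Since $b^{\kappa m}=b^mA^{\kappa m}$, the factor $(|a|+1)^{c_4m}$ of Theorem~\ref{thFR} becomes $A^{\kappa m}$. In this factor the exponent of $|a|^m$ is close to $1$ when $\log A/\log b$ is small, whatever the order of the differential equation. The restrictions on $B$ and $m$ disappear. We also obtain the best general value of $c_2$.

\begin{coro}\label{cor1}
Theorem~\ref{thFR} holds with any $c_2>1$ if $F$ is transcendental, and with any $c_2>k/(k-1)$ if $F$ has finite degree $k$. The constants $c_1,c_3,c_4$ then depend effectively on $c_2$ as well.
\end{coro}

Thus $2+\eps$ is admissible for every $F$, and $12$ becomes $1+\eps$ for the dilogarithm. A value $c_2<1$ would allow points outside the disk of convergence. A value $c_2<k/(k-1)$ fails for $F=(1-z)^{1/k}$, which is rational at $a/b$ when $b=u^k$ and $a=u^k-(u-1)^k\le ku^{k-1}$.

Because $C$ is polynomial in $1/\eps$, we may let $\eps$ tend to $0$ with $1/b$. This reaches points with $|a|=b^{1-o(1)}$.

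\begin{coro}\label{cor2}
Let $F\notin\Q(z)$ be a $G$-function. There are effective constants $\gamma>0$ and $b_0$, depending only on $F$, such that the following holds if $b\ge b_0$ and $0<|a/b|\le\exp(-(\log b)^{1-\gamma})$. The number $\alpha=F(a/b)$ is irrational if $F$ is transcendental. Whenever $\alpha$ is irrational we have, with effective measures,
$$
v_b(\alpha)\le\frac{\log|a|}{\log|b/a|}+\frac1{(\log b)^\gamma},\qquad
\mu(\alpha)\le\frac{2\log b}{\log|b/a|}+\frac1{(\log b)^\gamma}.
$$
\end{coro}

So the exponent of Bombieri and Mueller holds for every $G$-function. For fixed $a$ and large $b$, the number $\alpha$ is irrational by Theorem~\ref{thmain}\,$(ii)$. We then recover Zudilin's exponent $2+\eps$ in effective form, assuming only that $F\notin\Q(z)$.

\medskip

The same construction applies to linear forms. In the next theorem the functions need not be independent, or even distinct, and they need not form a solution of a differential system.

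\begin{theo}\label{thlin}
Let $F_1,\dots,F_r$ be non-zero $G$-functions. There is an effective constant $c_0>0$, depending only on them, with the following property. Let $\eps,a,C,A$ be as in Theorem~\ref{thmain}, let $b>A^{r+1}$ be an integer, and put $\kappa_r=\log b/\log(b/A^{r+1})$. For all integers $n$, $B_i\ne0$ and $m_i\ge0$, the number
$$
\Theta=n+\sum_{i=1}^rB_i\,b^{m_i}F_i(a/b)
$$
either is zero or satisfies
$$
|\Theta|\ge b^{-C}\prod_{i=1}^r\big(|B_i|^{1+\eps}A^{m_i}\big)^{-\kappa_r}.
$$
\end{theo}

Fischler and Rivoal used Theorem~\ref{thFR} to bound the number of consecutive repetitions of a pattern of fixed length in the expansion of $F(a/b)$. Theorem~\ref{thlin} handles two occurrences of a block at any distance from each other.

\begin{theo}\label{thdig}
Let $F\notin\Q(z)$ be a $G$-function. There is an effective constant $C_0$, depending only on $F$, with the following property. Let $a\ne0$, $g\ge2$ and $s\ge1$ be integers with $g^s>(C_0|a|)^8$. Let $0.a_1a_2\ldots$ be the expansion in base $g$ of the fractional part of $F(a/g^s)$. If $0\le i<j$ and $a_{i+1}\ldots a_{i+\ell}=a_{j+1}\ldots a_{j+\ell}$, then
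$$
\ell\le C_0s+\frac{6\log(C_0|a|)}{s\log g}\,j.
$$
Hence, for every $\ell$, the expansion contains at least $\frac{s\log g}{6\log(C_0|a|)}(\ell-C_0s)$ distinct blocks of length $\ell$.
\end{theo}

Let us indicate where the improvement comes from. We construct polynomials $Q(X)$ of large degree which are small at $F(a/b)$, together with some of their derivatives, as in the Thue--Siegel method. Their coefficients come from Pad\'e type approximants of unequal degrees. This is how Beukers \cite{Beu}, and then Fischler and Rivoal, exploit the factor $b^m$. To keep the order of the differential equation out of the exponents, we use the graded approximants of Chudnovsky \cite{Chu84} and Zudilin \cite{Zud}.

The difficult point with graded approximants is the zero estimate. It is the reason for Zudilin's assumptions, which were removed for $E$-functions in \cite{FRE} by a generalization of Shidlovsky's lemma. We do not prove that our approximants have full rank. Instead, we work in the space they span, whatever it is, and show that its small elements are enough. It may then happen that all our polynomials vanish at $x=n/(B\,b^m)$. In that case we divide them by a power of $X-x$. The division does not change the orders of vanishing at $z=0$ of the underlying functions, so the maximum principle shows that the quotients are still small.

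\medskip

Section~\ref{secpade} contains the construction, summarized in Proposition~\ref{prop}. Theorem~\ref{thmain} and its corollaries are proved in Section~\ref{secmain}, and Theorems~\ref{thlin} and~\ref{thdig} in Section~\ref{seclin}. Section~\ref{secrem} describes what remains open.

\section{Non-diagonal graded Pad\'e approximation}\label{secpade}

\subsection{Setting and statement}\label{ssset}

Let $F_1,\dots,F_r$ be non-zero $G$-functions. The letter $c$ denotes effective positive constants that depend only on these functions and may change from line to line.

Form a column $f={}^t(f_1,\dots,f_N)$ by listing each $F_i$ and its derivatives of order less than the order of its minimal homogeneous differential equation. Then $f$ is a solution of a system $Y'=M(z)Y$ over $\Q(z)$, which is block diagonal with companion blocks. Let $\cD\in\Z[z]$ be non-zero and such that $\cD M$ has entries in $\Z[z]$. Put $M_0=I$ and $M_{j+1}=M_j'+M_jM$, so that $Y^{(j)}=M_jY$. By induction, the entries of $\cD^jM_j/j!$ are polynomials of degree at most $cj$ with coefficients bounded by $e^{cj}$. We use the following classical result.

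\begin{theo}[Chudnovsky, Katz]\label{thCK}
$(i)$ There are positive integers $q_n\le e^{cn}$ such that $q_n\cD^jM_j/j!$ has entries in $\Z[z]$ for all $j\le n$.

$(ii)$ The system has a fundamental matrix $Y(z)=\Gamma(z)z^{\Xi}$, where $\Gamma$ is meromorphic at $0$ and $\Xi$ is a constant matrix with rational eigenvalues.
\end{theo}

See \cite[Theorem VIII.1.5 and Chapters III, VII]{DGS} or \cite[Chapters IV--VI]{And}; both properties pass from the blocks to $M$. The constant in $(i)$ is effective. Indeed, Chudnovsky's theorem bounds $\limsup\frac1n\log q_n$ explicitly, and the Dwork--Robba estimate \cite[Chapter IV]{DGS} turns this into a bound for every $n$.

Fix $0<\rho\le1/e$ such that $f$ is holomorphic for $|z|\le\rho$, and such that $\Gamma$, $\Gamma^{-1}$ and $1/\cD$ are holomorphic for $0<|z|\le\rho$.

Let $0<\eta\le\frac12$ be a parameter. We call a quantity \emph{moderate} if it is at most $\eta^{-c}$. The letter $K$ denotes moderate positive integers that depend only on $\eta$ and the $F_i$, and may change from line to line. A polynomial is \emph{moderate} if it has integer coefficients, degree at most $K$ and height at most $e^K$.

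Let $1\le d\le1/\eta$ be an integer. Let $\Omega(w)=(\Omega_{ij}(w))_{0\le i,j\le d}$ be a triangular matrix with $1$'s on the diagonal. We assume that each $\Omega_{ij}$ is the product of an integer of modulus at most $2^d$ and at most $|i-j|$ factors taken from $F_1(w),\dots,F_r(w)$. Given $\xi=a/b$ with $b\ge1$, we define linear forms
$$
L_i(v)=\sum_{j=0}^d\Omega_{ij}(\xi)\,v_j,\qquad 0\le i\le d.
$$
For any linear form $\lambda$, let $\|\lambda\|$ be the sum of the moduli of its coefficients.

\begin{prop}\label{prop}
There is a moderate $K_0$ with the following property. Assume that $0<|\xi|\le e^{-K_0}$ and $K_0\le\Delta\le H$. Let $p_0,\dots,p_d,h_0,\dots,h_d$ be integers in $[0,H]$ such that
\begin{equation}\label{eqhyp}
\max_i|p_i-h_i|\le\Delta\qquad\text{and}\qquad\sum_{i=0}^d(p_i-h_i)\ge\eta\Delta.
\end{equation}
Then there is a non-empty finite set $\cV\subset\Q^{d+1}\setminus\{0\}$ such that:

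$(i)$ $b^{p_i}v_i\in\Z$ for all $v\in\cV$ and all $i$.

$(ii)$ Let $h\in[0,H]$ be an integer. If a linear form $\lambda$ on $\C^{d+1}$ coincides on $\cV$ with a linear combination of the $L_i$ for which $h_i\ge h$, then
$$
|\lambda(v)|\le\|\lambda\|\,e^{K_0H}\,b^{\eta\Delta}\,|\xi|^h\qquad\text{for all }v\in\cV.
$$
\end{prop}

The bound in $(ii)$ does not involve the coefficients of the linear combination. This matters, because they will be very large. The rest of this section proves the proposition. Reversing the order of the indices if necessary, we assume that $\Omega$ is upper triangular.

\subsection{Monomials in the resolvent}

The resolvent of the system is
$$
\cR(w,z)=Y(w)Y(z)^{-1}=\sum_{j\ge0}\frac{M_j(z)}{j!}(w-z)^j.
$$
It satisfies
\begin{equation}\label{eqres}
f(w)=\cR(w,z)f(z)\qquad\text{and}\qquad\partial_z\cR(w,z)=-\cR(w,z)M(z).
\end{equation}
By a \emph{monomial of degree $s$} we mean a product of $s$ entries of $\cR$. By Theorem~\ref{thCK}\,$(i)$, a monomial $u$ of degree at most $s$ has an expansion
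\begin{equation}\label{eqexp}
u(w,z)=\sum_{j\ge0}\frac{U_j(z)}{\cD(z)^j}(w-z)^j,\qquad\deg U_j\le cj,\qquad q_n^sU_j\in\Z[z]\ \text{ for }j\le n,
\end{equation}
where the coefficients of $U_j$ are bounded by $e^{c(j+s)}$.

The monomials of degree at most $s$ span a $\Q(z)$-subspace $\mathcal A_s$ of $\Q(z)[[w-z]]$, which is stable under $\partial_z$ by \eqref{eqres}. Its dimension $\nu_s$ is non-decreasing in $s$, and $1\le\nu_s\le(s+1)^{N^2}$. Since $(1+\eta^2)^j>(jd+1)^{N^2}$ for some moderate $j$, there is a moderate $S\ge d$, a multiple of $d$, such that
\begin{equation}\label{eqfol}
\nu_S\le(1+\eta^2)\,\nu_{S-d}.
\end{equation}
This use of polynomial growth is familiar from the functional analogues of Roth's theorem \cite{CC83,Ste}. Put $\nu=\nu_S$. Choose monomials $u_1,\dots,u_\nu$ such that, for every $s\le S$, the first $\nu_s$ of them have degree at most $s$ and form a basis of $\mathcal A_s$.

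\begin{lem}\label{lemmon}
There is a moderate polynomial $\Lambda(z)\ne0$ such that:

$(i)$ If $u$ is a monomial of degree at most $s\le S$, then $\Lambda u$ is a linear combination of $u_1,\dots,u_{\nu_s}$ whose coefficients are moderate polynomials in $z$.

$(ii)$ The matrix $\mathsf U(z)=\big(\frac1{j!}\partial_w^ju_l(z,z)\big)_{0\le j<\nu,\,1\le l\le\nu}$ is invertible wherever $\Lambda\cD\ne0$.
\end{lem}

\begin{proof}
The orders in $w-z$ of the non-zero elements of $\mathcal A_S$ form a set of exactly $\nu$ integers. The derivation $\partial_z$ lowers a positive order by exactly one, so this set is $\{0,\dots,\nu-1\}$. Hence $\det\mathsf U\ne0$. By \eqref{eqexp}, the entries of $q_\nu^S\cD^\nu\mathsf U$ are moderate polynomials. Let $\Lambda$ be the determinant of this matrix; then $(ii)$ holds. For $(i)$, write $u$ in the basis $(u_l)$, compare the first $\nu$ coefficients in $w-z$, and apply Cramer's rule.
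\end{proof}

We take $K_0$ so large that $|\xi|\le\rho/2$ and $b\ge10$, and that $\Lambda$ has no root in $0<|z|\le e^{-K_0}$. Then $z\Lambda\cD$ does not vanish at $\xi$.

\subsection{Construction of the approximants}

We consider vectors $\bx=(x_{i,l})$ of functions of $z$, indexed by $0\le i\le d$ and $1\le l\le\nu_{S-i}$. The number $J$ of components is moderate. To $\bx$ we attach the column $P(\bx)$ with entries
$$
P_i(\bx)(w,z)=\Lambda(z)^i\sum_{l=1}^{\nu_{S-i}}x_{i,l}(z)\,u_l(w,z),\qquad0\le i\le d.
$$
By Lemma~\ref{lemmon}\,$(ii)$, $P(\bx)$ determines $\bx$.

Let $j>i$ and $l\le\nu_{S-j}$. By \eqref{eqres}, $\Omega_{ij}(w)u_l$ is a combination of monomials of degree at most $S-i$, whose coefficients are moderate polynomials in $f(z)$. Since $P_j$ carries the factor $\Lambda^j$ and $j\ge i+1$, Lemma~\ref{lemmon}\,$(i)$ gives
\begin{equation}\label{eqy}
\Omega(w)P(\bx)=P(\by),\qquad y_{i,l}=x_{i,l}+\sum_{j>i}\sum_{l'}\omega_{i,l,j,l'}\,x_{j,l'},
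\end{equation}
where the $\omega$'s are moderate polynomials in $z,f_1(z),\dots,f_N(z)$. In particular they are holomorphic for $|z|\le\rho$. Their Taylor coefficients at $0$ of order at most $H$ are rational numbers whose moduli and common denominator are at most $e^{KH}$.

For $n\ge0$, let $\cE_n$ be the $\Q$-vector space of the $\bx\in\Q[z]^J$ such that
$$
\deg x_{i,l}\le p_i+n\qquad\text{and}\qquad\ord_0y_{i,l}\ge h_i\qquad\text{for all }i,l.
$$
By \eqref{eqhyp} and \eqref{eqfol},
$$
\sum_i\nu_{S-i}(p_i-h_i)\ge\nu_{S-d}\,(\eta\Delta-d\eta^2\Delta)\ge0.
$$
So $\cE_0$ is defined by fewer equations than unknowns, and $\cE_0\ne\{0\}$.

Define an operator $\nabla$ by $P(\nabla\bx)=z\Lambda\cD\,\partial_zP(\bx)$. By \eqref{eqres} and Lemma~\ref{lemmon}\,$(i)$,
$$
\nabla\bx=z\Lambda\cD\,\bx'+z\,\mathsf B\,\bx,
$$
where $\mathsf B$ is a matrix of moderate polynomials, block diagonal with respect to $i$. Since $\Omega(w)$ does not depend on $z$, the vector attached to $\nabla\bx$ by \eqref{eqy} is $\nabla\by$. Moreover $\nabla$ preserves the vanishing conditions at $0$. Therefore, for some moderate integer $K_1\ge1$,
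\begin{equation}\label{eqnabla}
\nabla\cE_n\subset\cE_{n+K_1}\qquad(n\ge0).
\end{equation}

From now on $T$ is an integer with $K_1\le T\le\Delta$. It will be chosen last, and no constant $K$ depends on it. The next lemma is in the spirit of Faltings' version of Siegel's lemma \cite{Fal}.

\begin{lem}\label{lemsiegel}
For $n\le JT$, the elements of $\cE_n$ whose coefficients are integers bounded by $\exp(KH\Delta/T)$ span a subspace of codimension less than $T$ in $\cE_n$.
\end{lem}

\begin{proof}
Put $e_i=\min(p_i,h_i)$. Call \emph{free} the coefficients of $z^j$ in $x_{i,l}$ with $e_i\le j\le p_i+n$. Their number $U$ is at most $J(\Delta+JT+1)\le e^{KH}$.

Use the conditions $\ord_0y_{i,l}\ge e_i$ for $i=d,d-1,\dots,0$ in turn. By \eqref{eqy}, they express the other coefficients as linear forms in the free ones. There are $d+1$ steps, so the coefficients of these forms have moduli and common denominator at most $e^{KH}$. The remaining conditions concern the coefficients of $z^j$ in $y_{i,l}$ with $e_i\le j<h_i$. They form a system of rank $V\le J\Delta$ in the free unknowns, which we may write with integer coefficients bounded by some $X$ with $1\le X\le e^{KH}$. We keep $V$ independent equations.

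Let $\mathcal S$ be the span of the integer solutions bounded by $2(UX)^{V/T}$. Suppose that $\dim\mathcal S\le U-V-T$. Choose $\dim\mathcal S$ unknowns that do not vanish simultaneously at any non-zero point of $\mathcal S$, and set them equal to $0$. At least $V+T$ unknowns remain. Siegel's lemma \cite[Chapter 3, Lemma 11]{Shi} then gives a non-zero integer solution bounded by $2(UX)^{V/T}$. It lies outside $\mathcal S$, a contradiction. So $\mathcal S$ has codimension less than $T$ in the space of solutions. Restoring the eliminated coefficients and clearing their denominators costs a factor $e^{KH}$.
\end{proof}

\subsection{A substitute for the zero estimate}

The $\Q(z)$-spans of $\cE_0,\cE_T,\dots,\cE_{JT}$ form an increasing chain of $J+1$ non-zero subspaces of $\Q(z)^J$. Hence there is an $n\le(J-1)T$ such that $\cE_n$ and $\cE:=\cE_{n+T}$ have the same span $\cN$. By \eqref{eqnabla}, $\nabla\cN\subset\cN$.

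Let $\sigma\ge0$ be the least integer such that the $\Q(z)$-linear map
$$
\pi(\bx)(z)=\frac1{\sigma!}\,\partial_w^\sigma P(\bx)(\xi,z)
$$
is not identically zero on $\cN$. By Lemma~\ref{lemmon}\,$(ii)$, the matrix $\big(\partial_w^ju_l(\xi,z)\big)_{j<\nu,\,l\le\nu}$ is invertible for $z$ near $\xi$. Hence $\sigma$ exists and $\sigma<\nu$. The definition of $\nabla$ gives the first identity below. The second follows from \eqref{eqy}, Leibniz' formula and the minimality of $\sigma$:
\begin{equation}\label{eqpi}
\pi(\nabla\bx)=z\Lambda\cD\,\pi(\bx)',\qquad\Omega(\xi)\,\pi(\bx)=\pi(\by)\qquad(\bx\in\cN).
\end{equation}

For $\bx\in\cE$, the Taylor coefficients of $\pi(\bx)$ at $z=\xi$ lie in $\Q^{d+1}$, by \eqref{eqexp}. Let $W$ be the $\Q$-span of all these coefficients, for all $\bx\in\cE$. Then $W\ne\{0\}$.

\begin{lem}\label{lemzero}
If $\cE'$ is a subspace of codimension less than $T$ in $\cE$, then $W$ is spanned by the Taylor coefficients at $\xi$ of order less than $T$ of the $\pi(\bx)$ with $\bx\in\cE'$.
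\end{lem}

\begin{proof}
We first find a basis $\bx_1,\dots,\bx_e$ of $\cN$, contained in $\cE_n$, whose values at $\xi$ are linearly independent. Start from any basis contained in $\cE_n$. If a non-trivial rational combination $\bx$ of its elements vanishes at $\xi$, then $\bx/(z-\xi)\in\cE_n$, because $\xi\ne0$. Substitute this vector for one of the elements that occur in $\bx$. Up to a constant, this divides all maximal minors of the basis by $z-\xi$, so the process stops.

By Cramer's rule, each $\nabla\bx_j$ is a combination of $\bx_1,\dots,\bx_e$ with coefficients regular at $\xi$. Let $\lambda$ be a rational linear form which is not identically zero on $W$. The functions $\phi_j=\lambda(\pi(\bx_j))$ are not all identically zero. By \eqref{eqpi} they satisfy a linear differential system which is regular at $\xi$. Therefore $\phi_j(\xi)\ne0$ for some $j$.

The vectors $(z-\xi)^i\bx_j$ with $0\le i<T$ belong to $\cE$. They show that the map
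$$
\cE\longrightarrow\Q[[z-\xi]]/(z-\xi)^T,\qquad\bx\longmapsto\lambda(\pi(\bx)),
$$
is onto. Its kernel has codimension $T$, so it does not contain $\cE'$. Thus $\lambda$ does not vanish on all the Taylor coefficients in the statement, which proves the lemma.
\end{proof}

\subsection{Arithmetic and analytic estimates}

Call $\bx\in\cE$ \emph{small} if it is one of the elements described in Lemma~\ref{lemsiegel}. Put $\tilde u_l(z)=\frac1{\sigma!}\partial_w^\sigma u_l(\xi,z)$. By \eqref{eqpi},
\begin{equation}\label{eqtwo}
\pi(\bx)_i=\Lambda^i\sum_lx_{i,l}\,\tilde u_l,\qquad L_i(\pi(\bx))=\Lambda^i\sum_ly_{i,l}\,\tilde u_l.
\end{equation}

If $\bx$ is small, then $\Lambda^ix_{i,l}\in\Z[z]$ has degree at most $p_i+KT$. Its Taylor coefficients at $\xi$ therefore lie in $b^{-p_i-KT}\Z$. Put $T'=T+\nu$. By \eqref{eqexp}, the Taylor coefficients of $u_l$ at $(\xi,\xi)$ of total order at most $T'$ become integers when multiplied by $q_{T'}^S(b^c\cD(\xi))^{2T'}$, for a suitable integer $c$. So there is a positive integer $E\le b^{KT}$ such that all the vectors
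$$
v=\frac E{j!}\,\pi(\bx)^{(j)}(\xi),\qquad\bx\text{ small},\quad0\le j<T,
$$
satisfy $b^{p_i}v_i\in\Z$. Let $\cV$ be the set of the non-zero ones. By Lemmas~\ref{lemsiegel} and~\ref{lemzero}, $\cV$ spans $W$. In particular $\cV$ is not empty, and part $(i)$ of the proposition holds.

\medskip

For part $(ii)$, write $z=e^\zeta$ with $\zeta$ in the half-plane $\cH=\{\operatorname{Re}\zeta\le\log\rho\}$. The eigenvalues of $\Xi$ are real, so the entries of $Y(z)^{\pm1}$ are bounded on $\cH$ by $|\zeta/z|^c$. Lift the disk $\mathbb D=\{|z-\xi|\le|\xi|/2\}$ to $\cH$ with $|\operatorname{Im}\zeta|\le2\pi$. Since $|\xi|\ge1/b$, we have $|\zeta/z|\le2b^2$ on $\mathbb D$. Cauchy's inequality in $w\in\mathbb D$ shows that the $\tilde u_l$ extend holomorphically to $\cH$ and satisfy there
$$
|\tilde u_l|\le b^{K_2}\,|\zeta/z|^{K_2},
$$
for a moderate integer $K_2$.

Let $\lambda$ and $h$ be as in $(ii)$, let $\bx$ be small, and put $\phi=\lambda(\pi(\bx))$. Since $\cV$ spans $W$, the form $\lambda$ agrees on every Taylor coefficient of $\pi(\bx)$ with a fixed combination of the $L_i$ such that $h_i\ge h$. So $\phi$ is the same combination of the functions $L_i(\pi(\bx))$. By the second formula in \eqref{eqtwo}, the holomorphic function
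$$
\psi(\zeta)=\phi\cdot z^{-h}\,(z/\zeta)^{K_2}
$$
is bounded on $\cH$. On the boundary line, where $|z|=\rho$, the first formula in \eqref{eqtwo} gives
$$
|\psi|\le\|\lambda\|\,b^{K}\exp(KH\Delta/T).
$$
By the Phragm\'en--Lindel\"of principle for bounded functions in a half-plane, this bound holds on all of $\cH$. Hence $|\phi|\le\|\lambda\|\,b^K\exp(KH\Delta/T)\,|\xi|^h$ on $\mathbb D$. Cauchy's inequality on $\mathbb D$ now yields a moderate $K_3\ge1$ such that
$$
|\lambda(v)|\le\|\lambda\|\,\exp(K_3H\Delta/T)\,b^{K_3T}\,|\xi|^h\qquad(v\in\cV).
$$
Finally we take $T=\lfloor\eta\Delta/K_3\rfloor$ and $K_0\ge2K_1K_3^2/\eta$. Then $K_1\le T\le\Delta$ and $K_3\Delta/T\le K_0$. Proposition~\ref{prop} is proved.

\section{Proof of Theorem~\ref{thmain}}\label{secmain}

In this section $r=1$, $F_1=F$, $\xi=a/b$ and $\alpha=F(\xi)$. We first derive the general inequality \eqref{eqgen}. Then we choose its parameters to obtain part $(i)$. Part $(ii)$ and the corollaries come last.

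\subsection{A general inequality}

Let $x=n/(B\,b^m)$ with $0<|\alpha-x|\le1$. Take $\Omega_{ij}(w)=\binom jiF(w)^{j-i}$ for $j\ge i$. With $Q_v(X)=\sum_{j=0}^dv_jX^j$, we then have $L_i(v)=Q_v^{(i)}(\alpha)/i!$. Suppose that the assumptions of Proposition~\ref{prop} hold, and that $h_0\ge h_1\ge\dots\ge h_d$.

Let $t\ge0$ be the largest integer such that $(X-x)^t$ divides $Q_v$ for all $v\in\cV$. For any $v\in\C^{d+1}$ put
$$
\widetilde Q_v(X)=\sum_{j\ge t}\frac{Q_v^{(j)}(x)}{j!}(X-x)^{j-t},\qquad\lambda_i(v)=\frac{\widetilde Q_v^{(i)}(\alpha)}{i!}.
$$
Since $|\alpha|,|x|\le c$, we have $\|\lambda_i\|\le c^d$. For $v\in\cV$ we have $\widetilde Q_v=Q_v\cdot(X-x)^{-t}$. As $\alpha\ne x$, Leibniz' formula shows that $\lambda_i$ coincides on $\cV$ with a combination of $L_0,\dots,L_i$. So Proposition~\ref{prop}\,$(ii)$ applies to $\lambda_i$ with $h=h_i$.

By the choice of $t$, there is a $v\in\cV$ for which the number
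$$
\widetilde Q_v(x)=\sum_{j\ge t}\binom jtv_jx^{j-t}=\sum_{i=0}^d\lambda_i(v)(x-\alpha)^i
$$
is not zero. We bound its denominator by the first expression and Proposition~\ref{prop}\,$(i)$, and its modulus by the second expression. This gives
\begin{equation}\label{eqgen}
B^{-d}\,b^{-\max_i(p_i+im)}\le c^d\,e^{K_0H}\,b^{\eta\Delta}\max_{0\le i\le d}|\xi|^{h_i}|\alpha-x|^i.
\end{equation}

\subsection{Choice of the parameters}

Take $d=\lceil44/\eps^3\rceil$ and $\eta=1/d^2$. Choose $C'\le\eps^{-c}$ such that $C'\ge5K_0d^2/\eps$ and such that $2^{C'}$ exceeds the factor $c^d$ in \eqref{eqgen}. We take $c_0$ so large that $C\ge5C'/\eps$. Put
$$
\theta=\frac{C'+\log|a|}{\log b},\qquad\tau=\frac1{1-\theta},\qquad\ell=C'+\frac{\log B}{\log b}+\frac{\eps\theta m}3,\qquad G=m+(2+\eps)\ell.
$$
The assumption $b>A$ gives $(1+\eps)\theta<1$. Hence $|\xi|\le e^{-K_0}$, and
\begin{equation}\label{eqpar}
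|\xi|\le b^{-1/\tau},\qquad1\le\tau\le\frac2\eps,\qquad\theta G\le\frac{5\ell}\eps,\qquad(\tau-1)G=\tau\theta G\le\frac{10\ell}{\eps^2}.
\end{equation}
With $y_+=\max(y,0)$, we choose
$$
p_i=\big\lceil(d-i)m+(1+\tfrac34\eps)d\ell\big\rceil,\qquad h_i=\big\lfloor\tau G\,(d-i\tau)_+\big\rfloor,\qquad\Delta=d^2\ell,\qquad H=d^2G.
$$
The $h_i$ are non-increasing, all $p_i$ and $h_i$ lie in $[0,H]$, and $K_0\le\Delta\le H$.

Let us verify \eqref{eqhyp}. We have
$$
|p_i-(d-i)G|\le2d\ell\qquad\text{and}\qquad|h_i-(d-i)G|\le1+d(\tau-1)G.
$$
By \eqref{eqpar}, it follows that $|p_i-h_i|\le(3+10/\eps^2)d\ell\le\Delta$. Next, let $j\le d-1$ be the last index such that $d-j\tau>0$. Maximizing a quadratic polynomial in $\tau$, we get
$$
\tau\sum_{i=1}^d(d-i\tau)_+=j\tau\Big(d-\frac{j+1}2\,\tau\Big)\le\frac{jd^2}{2(j+1)}\le\frac{d(d-1)}2.
$$
Therefore
$$
\sum_ih_i\le\frac{d(d+1)}2\,G+d(\tau-1)G,\qquad\text{while}\qquad\sum_ip_i\ge\frac{d(d+1)}2\Big(G+\frac{\eps\ell}2\Big).
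$$
So $\sum_i(p_i-h_i)\ge d\ell\,(d\eps/4-10/\eps^2)\ge d\ell\ge\eta\Delta$, as required.

\medskip

Suppose now that $0<|\alpha-x|\le b^{-\tau G}$. Each of the factors $c^d$, $e^{K_0H}$ and $b^{\eta\Delta}$ in \eqref{eqgen} is at most $b^\ell$. For the second one, this is because $K_0H/\log b\le K_0d^2\theta G/C'\le\ell$. Moreover $h_i/\tau+i\tau G\ge dG-1$ for every $i$. So the right-hand side of \eqref{eqgen} is at most $b^{-dG+3\ell+1}$. Since $B\le b^\ell$, the left-hand side is at least $b^{-dG+\eps d\ell/4-1}$. This is impossible, because $\eps d/4\ge44$ and $\ell\ge1$.

Hence $|\alpha-x|>b^{-\tau G}$ whenever $x\ne\alpha$. We have $\tau(1+\eps\theta)\le1/(1-(1+\eps)\theta)\le\kappa$, so that
$$
\tau G\le\kappa\Big(m+(2+\eps)\frac{\log B}{\log b}\Big)+\frac{5C'}\eps.
$$
This proves \eqref{eqmain}.

\subsection{Irrationality}

Here we follow the classical method of Siegel and Galochkin.

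\begin{lem}\label{lemrank}
Let $1\le s\le1/\eta$ and $0<|\xi|\le\rho/2$. Consider the products of at most $s$ of the functions $f_i$. Let $\nu$ be the dimension of their span over $\Q(z)$, and $\nu'$ the dimension of the span over $\Q$ of their values at $\xi$. Then
$$
\nu\log|b/a|\le(\nu'+\eta)\log b+K.
$$
\end{lem}

\begin{proof}
Over the local ring of $\Q[z]$ at $\xi$, the products generate a free module which is stable under $d/dz$. By Nakayama's lemma it has a basis $g_1,\dots,g_\nu$ consisting of such products. The $g_i$ satisfy a differential system regular at $\xi$. They have rational coefficients, so they are linearly independent over $\C(z)$. Their values at $\xi$ span a space of dimension $\nu'\ge1$. Note that $\nu$ is moderate.

Fix $0<\delta<\frac12$ and let $n$ tend to infinity. Siegel's lemma gives a non-zero $R=\sum_iP_ig_i$ with $\ord_0R\ge(\nu-\delta)n$, where the $P_i\in\Z[z]$ have degree at most $n$ and height at most $e^{Kn/\delta}$. Write each $R^{(j)}/j!$ with $j\le2\delta n$ in the basis $(g_i)$, and evaluate at $\xi$. This gives rational linear forms in $g_1(\xi),\dots,g_\nu(\xi)$. By Shidlovsky's lemma \cite[Chapter 3, Lemmas 8--10]{Shi}, these forms have rank $\nu$ when $n$ is large.

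By \eqref{eqres} and \eqref{eqexp}, the $g_i^{(j)}/j!$ with $j\le2\delta n$ are combinations of the products. For large $n$, the values at $\xi$ of the coefficients have moduli and common denominator at most $b^{K\delta n}$. Passing from the products to the basis $(g_i)$ costs a factor independent of $n$. After clearing denominators, the forms therefore have integer coefficients $O(X)$, where
$$
X=e^{Kn/\delta}\,b^{n+K\delta n}.
$$
By Schwarz's lemma and Cauchy's inequality, their values are $O(X|\xi|^{\nu n})$, after enlarging $K$.

Take $\nu-\nu'$ fixed independent integer relations between the $g_i(\xi)$, and complete them with $\nu'$ of our forms to an invertible matrix. Some $g_i(\xi)$ is non-zero, so a column operation shows that the determinant is $O(X^{\nu'}|\xi|^{\nu n})$. It is also a non-zero integer. Letting $n\to\infty$, we get $\nu\log|b/a|\le\nu'\big(K/\delta+(1+K\delta)\log b\big)$. The choice $\delta=\eta/(2K\nu)$ proves the lemma.
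\end{proof}

Suppose that $F(\xi)\in\Q$, and put now $\theta=(C+\log|a|)/\log b$, so that $1/\kappa=1-(1+\eps)\theta$. We shall apply Lemma~\ref{lemrank} with $1/\eta\le c/\eps$. If $c_0$ is large enough, it gives
\begin{equation}\label{eqrank}
1-\theta\le(\nu'+\eta)/\nu.
\end{equation}

Assume first that $k$ is finite. Each $f_i$ is a polynomial in $F$ over $\Q(z)$, and $\xi$ is not a pole of its coefficients if $c_0$ is large. So all the $f_i(\xi)$ are rational. With $s=k-1$ and $\eta=\eps/(2k)$, we have $\nu=k$ and $\nu'=1$. Then \eqref{eqrank} gives $\theta\ge(1-1/k)(1-\eps/2)$. Since $(1+\eps)(1-\eps/2)\ge1$, we obtain $\kappa\ge k$.

Assume now that $F$ is transcendental. Choose among the $f_i$ a transcendence basis $\varphi_1=F,\varphi_2,\dots,\varphi_e$ of $\Q(z,f_1,\dots,f_N)$ over $\Q(z)$. Choose a non-zero $\chi\in\Q[z,\varphi_1,\dots,\varphi_e]$ such that all the $\chi f_i$ are integral over this ring. If $g$ is a product of at most $s$ of the $f_i$, then $\chi^sg$ is a combination over $\Q[z]$ of the functions
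$$
\varphi_1^{i_1}\cdots\varphi_e^{i_e}\prod_j(\chi f_j)^{n_j},\qquad i_1,\dots,i_e\le cs,\quad n_j\le c.
$$
The non-zero power series $\chi$ does not vanish at $\xi$ if $c_0$ is large. Since $\varphi_1(\xi)\in\Q$, we get $\nu'\le cs^{e-1}$, whereas $\nu\ge s^e/e!$. With $s=\lceil c/\eps\rceil$ for a large $c$, and $\eta=1/s$, inequality \eqref{eqrank} gives $\theta\ge1-\eps/2$. So $(1+\eps)\theta\ge1$, contrary to $b>A$.

The algebraic relations between the $f_i$ used in these two cases depend only on $F$. They can be computed by the algorithm of Hrushovski and Feng, as explained in \cite[Section 3]{FRalg}. Theorem~\ref{thmain} is proved.

\subsection{The corollaries}

For Corollary~\ref{cor1}, choose $\eps$ such that $(1+\eps)k/(k-1)<c_2$, where $k/(k-1)$ means $1$ if $k=\infty$. Put $c_1=e^C$. If $b>(c_1|a|)^{c_2}$, then $b>A$ and $\kappa<\kappa^*:=c_2/(c_2-1-\eps)<k$. So $F(a/b)\notin\Q$. For $B\le b^t$, the right-hand side of \eqref{eqmain} is at least $b^{-C-3\kappa^*t}\,b^{-m}A^{-\kappa^*m}$. With $c_3=C+3\kappa^*t$, the condition on $m$ gives $b^{c_3}\le(|a|+1)^m$. Since $A\le(|a|+1)^{3C+2}$, we may take $c_4=1+(3C+2)\kappa^*$.

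For Corollary~\ref{cor2}, take $\gamma=1/(4c_0+4)$ and $\eps=(\log b)^{-4\gamma}$. Then $C=\eps\log b$ and $\log A\le\log|a|+3\eps\log b$. Put $\kappa_0=\log b/\log|b/a|$, so that $\kappa_0\le(\log b)^\gamma$. For large $b$ we have $b>A$ and $1/\kappa\ge1/\kappa_0-3\eps$. Hence $\kappa-\kappa_0$ and $(2+\eps)\kappa-2\kappa_0$ are both $O((\log b)^{-2\gamma})$. It remains to apply Theorem~\ref{thmain}, first with $B=1$ and then with $m=0$.

\section{Proofs of Theorems~\ref{thlin} and~\ref{thdig}}\label{seclin}

\subsection{Linear forms}

We apply Proposition~\ref{prop} with $d=r$, $\eta=\eps^2/(30r)$ and
$$
L_0(v)=v_0,\qquad L_i(v)=v_i-F_i(\xi)v_0\quad(1\le i\le r).
$$
Choose $C'\le\eps^{-c}$ such that $C'\ge3K_0/\eta$, and such that $2^{C'}$ exceeds $2r$ and all the $\|L_i\|$. Take $c_0$ so large that $C\ge22rC'/\eps$. Put
$$
\theta=\frac{C'+\log|a|}{\log b},\qquad\tau=\frac1{1-\theta},\qquad\tau_r=\frac1{1-(r+1)\theta}.
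$$
The assumption $b>A^{r+1}$ gives $|\xi|\le e^{-K_0}$ and $1\le\tau_r\le\min(\kappa_r,2/\eps)$. With $\beta_i=\log|B_i|/\log b$, let
$$
\Sigma=\sum_{i=1}^r(\beta_i+\theta m_i),\qquad\ell=C'+\frac{\eps\Sigma}{11r},\qquad q=\lceil\tau_r(\Sigma+6r\ell)\rceil.
$$
Then $\eta q\le\ell$. We choose $p_0=q$, $h_0=0$ and, for $1\le i\le r$,
$$
p_i=q+m_i,\qquad h_i=\lceil\tau(q+m_i+\beta_i+4\ell)\rceil.
$$
For $i\ge1$ we have $0\le h_i-p_i\le\tau(\theta q+\theta m_i+\beta_i+5\ell)$. Hence
$$
\sum_{i=0}^r(p_i-h_i)\ge\tau\big(q/\tau_r-\Sigma-5r\ell\big)\ge\ell\ge\eta q.
$$
In particular $h_i-p_i\le q$. So the proposition applies with $\Delta=q$ and $H=2q+\max_im_i$. We have $\theta H\le3q\le3\ell/\eta$, whence $e^{K_0H}\le b^\ell$. For the forms $L_i$, the bound in part $(ii)$ of the proposition is therefore at most $b^{3\ell-h/\tau}$. For $v\in\cV$ this gives
\begin{equation}\label{eqv}
|v_0|\le b^{3\ell},\qquad|B_iL_i(v)|\le b^{-q-m_i-\ell}\quad(1\le i\le r).
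\end{equation}

Suppose that $\Theta\ne0$. For $v\in\cV$ consider the integer
$$
I(v)=b^q\Big(nv_0+\sum_{i=1}^rB_ib^{m_i}v_i\Big)=b^q\Big(\Theta v_0+\sum_{i=1}^rB_ib^{m_i}L_i(v)\Big).
$$
Assume that $I$ vanishes on $\cV$. Then $L_0$ coincides on $\cV$ with a combination of $L_1,\dots,L_r$. Part $(ii)$ of the proposition with $h=\min_{i\ge1}h_i$ gives $|v_0|\le b^{-q-\ell}$, so $v_0=0$ by part $(i)$. Then \eqref{eqv} and part $(i)$ give $v=0$, a contradiction.

So $I(v)\ne0$ for some $v\in\cV$, and \eqref{eqv} yields $1\le b^{q+3\ell}|\Theta|+rb^{-\ell}$. Hence $|\Theta|\ge b^{-q-4\ell}$. Theorem~\ref{thlin} follows, because
$$
q+4\ell\le\tau_r(\Sigma+11r\ell)\le\kappa_r(1+\eps)\Sigma+C
\qquad\text{and}\qquad
b^{(1+\eps)\Sigma}\le\prod_i|B_i|^{1+\eps}A^{m_i}.
$$

\subsection{Expansions in integer bases}

Take $\eps=1/3$ and $b=g^s$. Choose $c_0$ admissible both in Theorem~\ref{thmain} and in Theorem~\ref{thlin} with $r=2$ and $F_1=F_2=F$. Put $C_0=\max(e^C,C+6)$. Then $b>A^6$, so $\kappa<2$ and $\kappa_2<2$. In particular $\alpha=F(a/b)$ is irrational.

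If the two blocks coincide, there is an integer $n$ such that
$$
0<|n+g^j\alpha-g^i\alpha|\le g^{-\ell}.
$$
Write $g^j=B_1b^{m_1}$ and $-g^i=B_2b^{m_2}$, with $|B_1|,|B_2|<b$ and $m_1,m_2\le j/s$. Theorem~\ref{thlin} gives $g^\ell\le b^{C+6}A^{4j/s}$. Since $A^4\le(C_0|a|)^6$, this is the first assertion of Theorem~\ref{thdig}. It shows that the blocks $a_{j+1}\ldots a_{j+\ell}$ with $0\le j<\frac{s\log g}{6\log(C_0|a|)}(\ell-C_0s)$ are pairwise distinct, which gives the second.

\section{Concluding remarks}\label{secrem}

We have not proved the conjectured equalities $v_b(F(a/b))=0$ and $\mu(F(a/b))=2$ at a fixed point. Even for $a=1$, our exponent $\kappa$ exceeds $1$ by a quantity of order $1/\log b$. This loss comes from the factor $e^{K_0H}$ in Proposition~\ref{prop}, that is, from the size and the denominators of the Taylor coefficients of $F$. For bounded $|a|$ and $B\le b^t$, inequality \eqref{eqmain} thus has the same shape as Theorem~\ref{thFR}. We have not computed $c_0$ in any example, and we claim no numerical improvement in that case.

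\medskip

One may also ask whether $\kappa$ can be replaced with $1+\eps$ in \eqref{eqmain}, effectively, in a range such as $|a|\le b^{1-\delta}$. This would give an effective form of Roth's theorem for radicals. Indeed, let $k\ge3$ and let $u/v$ be a convergent of $2^{1/k}$. Take $F=(1-z)^{1/k}$, $b=u^k$ and $a=u^k-2v^k$. Then $F(a/b)=2^{1/k}v/u$ and $|a|\ll b^{1-2/k}$. At these points $\kappa\le k/2+O_k(\eps)$ for large $u$, so Theorem~\ref{thmain} gives back Liouville's exponent $k$ for $2^{1/k}$, up to $O_k(\eps)$. Any smaller function of $\log|a|/\log b$ in place of $\kappa$ would therefore improve effectively on Liouville's inequality for these numbers.

\def\refname{Bibliography}
\begin{thebibliography}{99}

\bibitem{AmB} M. Amou, Y. Bugeaud, \emph{Exponents of Diophantine approximation and expansions in integer bases}, J. London Math. Soc. \textbf{81} (2010), 297--316.

\bibitem{And} Y. Andr\'e, \emph{$G$-functions and Geometry}, Aspects of Mathematics \textbf{E13}, Vieweg, 1989.

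\bibitem{Beu} F. Beukers, \emph{On the generalized Ramanujan--Nagell equation I}, Acta Arith. \textbf{38} (1980/81), 389--410.

\bibitem{Bom} E. Bombieri, \emph{On $G$-functions}, in: Recent Progress in Analytic Number Theory, vol.~2, Academic Press, 1981, 1--67.

\bibitem{BM} E. Bombieri, J. Mueller, \emph{On effective measures of irrationality for $\sqrt[r]{a/b}$ and related numbers}, J. reine angew. Math. \textbf{342} (1983), 173--196.

\bibitem{CC83} D. V. Chudnovsky, G. V. Chudnovsky, \emph{Rational approximations to solutions of linear differential equations}, Proc. Natl. Acad. Sci. USA \textbf{80} (1983), 5158--5162.

\bibitem{CC85} D. V. Chudnovsky, G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to Diophantine inequalities in values of $G$-functions}, Lecture Notes in Math. \textbf{1135}, Springer, 1985, 9--51.

\bibitem{Chu84} G. V. Chudnovsky, \emph{On some applications of diophantine approximations}, Proc. Natl. Acad. Sci. USA \textbf{81} (1984), 1926--1930.

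\bibitem{Chu26} G. V. Chudnovsky, \emph{Irrationality exponents of logarithmic numbers: values, quotients, and graded approximation}, preprint arXiv:2610.28079, 2026.

\bibitem{DGS} B. Dwork, G. Gerotto, F. J. Sullivan, \emph{An Introduction to $G$-functions}, Annals of Math. Studies \textbf{133}, Princeton University Press, 1994.

\bibitem{Fal} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. \textbf{133} (1991), 549--576.

\bibitem{FR} S. Fischler, T. Rivoal, \emph{Rational approximation to values of $G$-functions, and their expansions in integer bases}, Manuscripta Math. \textbf{155} (2018), 579--595; corrected version arXiv:1512.06534.

\bibitem{FRalg} S. Fischler, T. Rivoal, \emph{Effective algebraic independence of values of $E$-functions}, arXiv:1906.05589.

\bibitem{FRE} S. Fischler, T. Rivoal, \emph{Rational approximations to values of $E$-functions}, arXiv:2312.12043.

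\bibitem{Gal} A. I. Galochkin, \emph{Lower bounds of polynomials in the values of a certain class of analytic functions}, Mat. Sb. \textbf{95} (1974), 396--417.

\bibitem{LJZ} J. Liu, K. Jiang, P. Zhang, \emph{Irrationality exponents of logarithms of positive rational numbers}, preprint arXiv:2610.10192, 2026.

\bibitem{OAI} OpenAI, \emph{The irrationality exponent of $\pi$ is $2$}, preprint, github.com/openai/math, 2026.

\bibitem{Shi} A. B. Shidlovsky, \emph{Transcendental Numbers}, de Gruyter Studies in Mathematics \textbf{12}, 1989.

\bibitem{Ste} N. Steinmetz, \emph{Eine Verallgemeinerung des zweiten Nevanlinnaschen Hauptsatzes}, J. reine angew. Math. \textbf{368} (1986), 134--141.

\bibitem{Vaa} K. V\"a\"an\"anen, \emph{Pad\'e approximations of a class of $G$-functions and some applications}, arXiv:1807.10011.

\bibitem{Yu} Y.-K. Yu, \emph{Ridout's theorem for $\pi$}, preprint arXiv:2612.11441, 2026.

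\bibitem{Zud} W. Zudilin, \emph{On a measure of irrationality for values of $G$-functions}, Izv. Math. \textbf{60} (1996), 91--118.

\end{thebibliography}

\bigskip

\noindent Keywords: $G$-functions, effective irrationality measures, restricted denominators, graded Pad\'e approximation, block complexity.

\medskip

\noindent MSC 2020: 11J82 (Primary); 11A63, 11J91 (Secondary).

\end{document}
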